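\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On the symmetry and uniqueness of minimizers of\\ repulsive-attractive power-law interaction energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the interaction energy with potential $|z|^\gamma/\gamma-|z|^\alpha/\alpha$ for $-d<\alpha<\gamma<2$, a range in which it is not convex. We prove that its minimizers, local as well as global, are radially symmetric for all these exponents and in every dimension. We also prove that the global minimizer is unique up to translation if $\gamma>-2$ or $\alpha\le 4-d$, and hence always if $d\le6$. For $\gamma>-2$ there is no other local minimizer. Together with the known convex case, this gives radial symmetry of the global minimizers whenever $\alpha<2$ and $\gamma\le4$, and for $d\ge2$ neither bound can be raised. The main tool is an exact formula for the second variation along conformal flows of concentric spheres.
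\end{abstract}

\section{Introduction}
The interaction energy of a probability measure $\mu$ on $\R^d$ is
\begin{equation}\label{eq:E}
E[\mu]=\frac12\iint W(x-y)\,d\mu(x)\,d\mu(y),
\end{equation}
and this paper is about the power-law potentials
\begin{equation}\label{eq:W}
W(z)=w(|z|)=\frac{|z|^\gamma}{\gamma}-\frac{|z|^\alpha}{\alpha},\qquad -d<\alpha<\gamma,
\end{equation}
where $|z|^0/0$ stands for $\log|z|$. The profile $w$ decreases on $(0,1]$ and increases on $[1,\infty)$. By a \emph{local minimizer} we mean a probability measure with finite second moment and finite energy which minimizes $E$ in a neighbourhood for the Wasserstein distance $d_2$.

Minimizers of $E$ are stationary states of the aggregation equation $\rho_t=\nabla\cdot(\rho\nabla W*\rho)$, and they describe the shape of flocks in models of swarming \cite{KSUB,FHK,BCLR}. Carrillo, Chipot and Huang \cite{CCH} obtained global minimizers as limits of discrete ones when $\alpha\ge1$. Ca\~nizo, Carrillo and Patacchini \cite{CCP} proved that for all exponents in \eqref{eq:W} global minimizers exist and have compact support. They can be bounded densities \cite{CDM}, unbounded densities or spherical shells \cite{CS,FM}, or finite sums of Dirac masses \cite{CFP}. Simulations show that they may or may not inherit the rotational invariance of the energy \cite{KSUB,BCLR2}; see also \cite{Shu2}. Two basic questions are therefore for which exponents the minimizer is radial, and for which it is unique.

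The known positive answers come from convexity. If $2\le\gamma\le4$ and $\alpha<2$, then $E$ is strictly convex on measures with a given center of mass. This observation goes back to Lopes \cite{Lopes}, and it underlies the explicit solutions in \cite{CS,DLM1,Frank1,FM}. Shu \cite{Shu1} showed that for fixed $\alpha$ enough convexity survives when $\gamma$ is slightly below $2$ or slightly above $4$. On the line, displacement convexity gives uniqueness for $\alpha\le1\le\gamma$ \cite{CFeP,CCH}. For Newtonian repulsion there is also a uniqueness theorem within the class of radial equilibria supported on a ball \cite{FHK,FH}. In the other direction, symmetry is broken in dimensions $d\ge2$ if $\alpha>2$ \cite{CFP}, or if $\alpha=2$ and $\gamma>4$ \cite{DLM2}.

This leaves essentially the whole triangle
\begin{equation}\label{eq:range}
-d<\alpha<\gamma<2 .
\end{equation}
Here the attractive part of the energy is concave. Rearrangements, which are effective for purely attractive potentials \cite{CHVY}, lower this part but raise the repulsive one. Moreover, for $\alpha>2-d$ the Euler--Lagrange conditions form an obstacle problem of order $d+\alpha>2$, for which no comparison principle is available.

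Our aim is to treat the range \eqref{eq:range}. We show that \emph{every local minimizer is radially symmetric about its center of mass}, with no further condition on $d$, $\alpha$ or $\gamma$ (Theorem~\ref{thm:sym}, and Theorem~\ref{thm:uniq} for $d=1$). We show that \emph{if $\gamma>-2$ there is exactly one local minimizer up to translation} (Theorem~\ref{thm:uniq}), and that the global minimizer is also unique if $\alpha\le4-d$ (Theorem~\ref{thm:sing}). Both questions are thus answered in all of \eqref{eq:range} when $d\le6$. For $d\ge7$ and $4-d<\alpha<\gamma\le-2$ we obtain symmetry, but we do not prove uniqueness.

The strategy rests on the fact that $\widehat W$ is negative at low frequencies and positive at high ones. A perturbation which costs no energy should therefore become a perturbation which gains energy once its frequency is lowered, and multiplying by the coordinates lowers the frequency without enlarging the support. The product has zero mass, as it must, exactly when the original perturbation does not move the center of mass. This excludes translations but not rotations. Summing second variations over the coordinates, or over the conformal fields of a sphere, is an idea of Lawson and Simons \cite{LS}, and it is combined with a center of mass condition by Frank and Lieb \cite{FL1}. Section~\ref{sec:sym} applies it to the infinitesimal rotations of a minimizer and proves symmetry. In Section~\ref{sec:uniq} the same mechanism gives a spectral gap for a regularized problem, and uniqueness follows by continuation to a convex problem, a scheme used for fractional ground states by Frank and Lenzmann \cite{FLe}. Section~\ref{sec:rem} contains the most singular exponents, the resulting phase diagram, and the convergence of discrete minimizers.

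\section{Radial symmetry of minimizers}\label{sec:sym}
We assume \eqref{eq:range} unless stated otherwise. For signed measures we write
\[
Q(f,h)=\iint W(x-y)\,df(x)\,dh(y),\qquad Q(f)=Q(f,f),
\]
and we abbreviate other bilinear forms in the same way. A measure $f$ is \emph{centered} if $\int x\,df=0$. We set $M(\mu)=\int|x|^2d\mu$ and $\hat f(\xi)=\int e^{-i\xi\cdot x}df(x)$, and $r=|\xi|$ in Fourier integrals.

\subsection{Fourier representation and first variations}
For $-d<p<2$ let $K_p(z)=(1-|z|^p)/p$, with $K_0(z)=-\log|z|$, so that $W=K_\alpha-K_\gamma+\mathrm{const}$. We have
\begin{equation}\label{eq:sub}
K_p(z)=\int_0^\infty\big(e^{-\tau|z|^2}-e^{-\tau}\big)\,d\sigma_p(\tau),\qquad d\sigma_p=\frac{\tau^{-1-p/2}\,d\tau}{2\Gamma(1-p/2)} .
\end{equation}
Also $e^{-\tau|z|^2}=\int k_\tau(r)e^{i\xi\cdot z}d\xi$ with $k_\tau(r)=(4\pi\tau)^{-d/2}e^{-r^2/4\tau}$, and by scaling
\begin{equation}\label{eq:scal}
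\int_0^\infty k_\tau(r)\,d\sigma_p=c_p\,r^{-d-p},\qquad
\int_0^\infty\Big(|k_\tau''(r)|+\frac{|k_\tau'(r)|}{r}\Big)d\sigma_p=C_p\,r^{-d-p-2},
\end{equation}
with finite positive constants. Put
\[
A(r)=c_\alpha r^{-d-\alpha},\qquad B(r)=c_\gamma r^{-d-\gamma},\qquad [f]_p^2=c_p\int r^{-d-p}|\hat f|^2\,d\xi .
\]
There is $r_0>0$ such that $A<B$ on $(0,r_0)$ and $A>B$ on $(r_0,\infty)$.

Since Gaussians are positive definite, \eqref{eq:sub} shows that a sum of two compactly supported positive measures of finite energy has finite energy. Let $f$ be a compactly supported signed measure of mass zero such that $|f|$ has finite energy. Fubini's theorem gives $\iint K_p(x-y)\,df\,df=[f]_p^2$ for $p=\alpha,\gamma$, and therefore
\begin{equation}\label{eq:four}
Q(f)=[f]_\alpha^2-[f]_\gamma^2=\int(A-B)|\hat f|^2\,d\xi .
\end{equation}
If $f$ is also centered, then $\iint|x-y|^2df\,df=0$ and $\hat f=O(r^2)$. Multiplying \eqref{eq:sub} by $-|z|^2$ replaces $k_\tau$ by its Laplacian, and we find
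\begin{equation}\label{eq:four2}
-\iint|x-y|^2W(x-y)\,df\,df=\int\frac{b_\alpha A-b_\gamma B}{r^2}\,|\hat f|^2\,d\xi,\qquad b_p=(d+p)(p+2).
\end{equation}
The next inequality compares symbols of this type with $A-B$.

\begin{lem}\label{lem:symbol}
If $n>\max\{n',0\}$, there are $\lambda,c>0$ such that
\[
\frac{n'A-nB}{r^2}\le\lambda(A-B)-cB\qquad\text{for all }r>0 .
\]
\end{lem}
\begin{proof}
Choose $n_0$ with $\max\{n',0\}<n_0<n$ and set $\lambda=n_0/r_0^2$. Then
\[
\frac1B\Big(\lambda(A-B)-\frac{n'A-nB}{r^2}\Big)\ge n_0\Big(\frac1{r_0^2}-\frac1{r^2}\Big)\Big(\frac AB-1\Big)+\frac{n-n_0}{r^2}.
\]
The right side is continuous and positive, and it tends to $+\infty$ as $r\to0$ and as $r\to\infty$.
\end{proof}

Note that $w(\infty)=+\infty$ if $\gamma\ge0$ and $w(\infty)=0$ if $\gamma<0$. If $\mu$ is a probability measure with $M(\mu)\le M_0$, Chebyshev's inequality gives, for $|x|\ge2\max\{1,\sqrt{M_0}\}$,
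\begin{equation}\label{eq:far}
W*\mu(x)\ge\Big(1-\frac{4M_0}{|x|^2}\Big)w\Big(\frac{|x|}2\Big)+\frac{4M_0}{|x|^2}\,w(1).
\end{equation}
The right side tends to $w(\infty)$ as $|x|\to\infty$. We write $I_p[\mu]=\iint|x-y|^pd\mu\,d\mu$ and record some standard facts.

\begin{lem}\label{lem:EL}
Let $\mu$ be a local minimizer. Then $W*\mu=2E[\mu]$ holds $\mu$-a.e., and $Q(\psi\mu)\ge0$ for every bounded $\psi$ with $\int\psi\,d\mu=0$. Moreover $I_\alpha[\mu]=I_\gamma[\mu]$, $2E[\mu]<w(\infty)$, and $\mu$ has compact support.
\end{lem}
\begin{proof}
The first two claims follow from the variations $(1+t\psi)\mu$, and $I_\alpha=I_\gamma$ follows from dilations. If $\gamma<0$ we deduce $2E[\mu]=(\frac1\gamma-\frac1\alpha)I_\alpha[\mu]<0$. Thus $2E[\mu]<w(\infty)$ in all cases, and \eqref{eq:far} shows that the support is bounded.
\end{proof}

\subsection{Second variation along conformal flows}
Let $d\ge2$. We denote by $\nabla_S$ and $\Delta_S$ the gradient and the Laplacian of the unit sphere, acting on the angular variable. With $L_{ij}=x_i\partial_j-x_j\partial_i$ one has $|\nabla_S\varphi|^2=\sum_{i<j}|L_{ij}\varphi|^2$. Consider the vector fields
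\[
X_j(x)=|x|^2e_j-x_j\,x,\qquad j=1,\dots,d .
\]
They are tangent to the spheres about the origin, and
\begin{equation}\label{eq:D}
D_j:=X_j\cdot\nabla=\sum_ix_iL_{ij}=|x|\,e_j\cdot\nabla_S,\qquad \sum_jD_j^2=|x|^2\Delta_S,\qquad \dv X_j=(1-d)x_j .
\end{equation}
Let $T^j_t$ be the flow of $X_j$ and $J^j_t$ its Jacobian determinant. For a centered probability measure $\mu$ with compact support we set
\[
\mu^j_t=(T^j_t)_\#\big(J^j_t\mu\big),\qquad m_j(t)=\mu^j_t(\R^d).
\]
If $\mu$ has density $\rho$, then $\mu_t^j$ has density $\rho\circ T^j_{-t}$. In general $\partial_t\mu^j_t=-D_j\mu^j_t$ in the sense of distributions. At $t=0$ we have $\partial_tJ^j_t=(1-d)x_j$ and $\partial_t^2J_t^j=(d-1)^2x_j^2-(d-1)(|x|^2-x_j^2)$. Hence
\begin{equation}\label{eq:mass}
\sum_j\partial_t^2J^j_t\big|_{t=0}=0,\qquad m_j'(0)=0,\qquad\sum_jm_j''(0)=0 .
\end{equation}

The following identity is the key to symmetry. It requires neither minimality nor smoothness.

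\begin{lem}\label{lem:id}
Let $d\ge2$, and let $\mu$ be a centered probability measure with compact support and finite energy. Then $t\mapsto Q(\mu^j_t)$ is of class $C^2$, and
\begin{equation}\label{eq:id}
\sum_{j=1}^d\frac{d^2}{dt^2}\Big|_{t=0}Q(\mu^j_t)=\int\frac{a_\alpha A-a_\gamma B}{r^2}\,|\nabla_S\hat\mu|^2\,d\xi,\qquad a_p=(d+p)(2d+p-2).
\end{equation}
\end{lem}
\begin{proof}
Write $\varphi=\hat\mu$ and $\xi=r\omega$. The operators $L_{ij}$ commute with the Fourier transform, so \eqref{eq:D} gives
\begin{equation}\label{eq:pt}
\sum_j\partial_t^2\big|\widehat{\mu^j_t}\big|^2\Big|_{t=0}=2|Z|^2-2\re\big(\bar\varphi\,\Delta\Delta_S\varphi\big),\qquad Z_j=\sum_i\partial_iL_{ij}\varphi .
\end{equation}
In polar coordinates,
\[
Z=(d-1)\nabla\varphi+r\partial_r\nabla\varphi-\xi\,\Delta\varphi=\nabla_S\varphi_r+\frac{d-2}{r}\nabla_S\varphi-\frac{\omega}{r}\Delta_S\varphi .
\]
Let $N(r)=\int|\nabla_S\varphi(r\omega)|^2d\omega$, the integral being over the unit sphere. Then
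\begin{align*}
\int|Z|^2d\omega&=\int|\nabla_S\varphi_r|^2d\omega+\frac{d-2}{r}N'+\frac{(d-2)^2}{r^2}N+\frac1{r^2}\int|\Delta_S\varphi|^2d\omega,\\
-\re\int\bar\varphi\,\Delta\Delta_S\varphi\,d\omega&=\re\int\nabla_S\bar\varphi\cdot\nabla_S\varphi_{rr}\,d\omega+\frac{d-1}{2r}N'-\frac1{r^2}\int|\Delta_S\varphi|^2d\omega .
\end{align*}
The last terms cancel in the sum, and the first terms add up to $N''/2$. So the integral of \eqref{eq:pt} over the sphere of radius $r$ equals $(r^{d-1}N')'+2(d-2)(r^{d-2}N)'$. We multiply by $k_\tau$ and integrate by parts. There are no boundary terms, because $\nabla\varphi(0)=0$ gives $N=O(r^4)$ and $N'=O(r^3)$ at the origin. The result is
\begin{equation}\label{eq:gauss}
\sum_j\frac{d^2}{dt^2}\Big|_{t=0}\iint e^{-\tau|x-y|^2}d\mu^j_t\,d\mu^j_t=\int\Big(k_\tau''-\frac{d-3}{r}k_\tau'\Big)|\nabla_S\varphi|^2\,d\xi .
\end{equation}
By \eqref{eq:mass}, adding a constant to the kernel does not change the left side. We subtract $e^{-\tau}$ and integrate against $d\sigma_p$ for $p=\alpha,\gamma$. Since $(\partial_r^2-\frac{d-3}r\partial_r)r^{-d-p}=a_pr^{-d-p-2}$, this yields \eqref{eq:id}.

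It remains to justify the interchanges. For $x,y$ in the support of $\mu$ and bounded $t$, the vector $z_t=T^j_tx-T^j_ty$ has length comparable to $|x-y|$, and $|\dot z_t|+|\ddot z_t|\le C|x-y|$. The $t$-derivatives of order at most two of $(e^{-\tau|z_t|^2}-e^{-\tau})J^j_t(x)J^j_t(y)$ are thus bounded by
\[
C\big|e^{-\tau|x-y|^2}-e^{-\tau}\big|+C\tau|x-y|^2e^{-\tau|x-y|^2/C}.
\]
The $\sigma_p$-integral of this bound is at most $C(1+|K_p(x-y)|)$, which is $\mu\otimes\mu$-integrable. This deals with the left side of \eqref{eq:gauss}, and shows that $\iint K_p(x-y)\,d\mu_t^jd\mu_t^j$ is $C^2$ in $t$. On the right side we use \eqref{eq:scal} together with
\[
c_p\int r^{-d-p-2}|\nabla_S\varphi|^2d\xi\le c_p\int r^{-d-p}|\nabla\varphi|^2d\xi=\sum_k[x_k\mu]_p^2<\infty ,
\]
which holds because the measures $x_k\mu$ have mass zero.
\end{proof}

We can now prove symmetry. The argument allows an arbitrary convex local term, such as nonlinear diffusion or an upper bound on the density.

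\begin{thm}\label{thm:sym}
Let $d\ge2$ and $-d<\alpha<\gamma<2$. Then every local minimizer of $E$, and in particular every global minimizer, is radially symmetric about its center of mass.

The same holds for every compactly supported probability density which is a $d_2$-local minimizer among densities, with finite value, of $E[\rho]+\int\Phi(\rho)\,dx$, where $\Phi:[0,\infty)\to[0,\infty]$ is convex and $\Phi(0)=0$.
\end{thm}
\begin{proof}
We prove both statements at once; for the first, omit the terms containing $\Phi$. Let $\mu$ be the minimizer, translated so that it is centered. It has compact support, by Lemma~\ref{lem:EL} or by assumption.

Let $\nu_t$ be the rotation of $\mu$ by the angle $t$ in the $(x_i,x_j)$-plane. As in \cite{Lopes,CS}, we compare $\mu$ with $\frac12(\mu+\nu_t)$. The interaction energy of this measure is $E[\mu]-\frac18Q(\mu-\nu_t)$, and its $\Phi$-term is at most that of $\mu$. Hence $Q(\mu-\nu_t)\le0$ for small $t$, that is,
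\[
\int_{r>r_0}(A-B)\frac{|\hat\mu-\hat\nu_t|^2}{t^2}\,d\xi\le\int_{r<r_0}(B-A)\frac{|\hat\mu-\hat\nu_t|^2}{t^2}\,d\xi .
\]
We let $t\to0$, using Fatou's lemma on the left and the bound $|\hat\mu-\hat\nu_t|\le C|t|r^2$ on the right. Summing over $i<j$ we get
\begin{equation}\label{eq:first}
\int(A-B)\,|\nabla_S\hat\mu|^2\,d\xi\le0,
\end{equation}
where the integral converges absolutely.

Next we compare $\mu$ with $\mu^j_t$, after restoring the mass. For $s>0$ let $\mu^j_{t,s}$ be $s^{-1}$ times the image of $\mu_t^j$ under $x\mapsto s^{-1/d}x$. If $\mu$ has density $\rho$, this measure has density $\rho(T^j_{-t}(s^{1/d}x))$. Its total energy is therefore
\[
\Theta_j(t,s)=\frac12Q(\mu^j_{t,s})+\frac1s\int\Phi(\rho)J^j_t\,dx .
\]
By homogeneity and the proof of Lemma~\ref{lem:id}, $\Theta_j$ is of class $C^2$. The function $\Theta_j(0,\cdot)$ does not depend on $j$. For $s=m_j(t)$ we obtain a probability measure which tends to $\mu$ in $d_2$ as $t\to0$, so $\Theta_j(t,m_j(t))$ has a local minimum at $t=0$. As $m_j'(0)=0$, it follows that
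\[
\partial_t^2\Theta_j(0,1)+\partial_s\Theta_j(0,1)\,m_j''(0)\ge0 .
\]
When we sum over $j$, the second term and the $\Phi$-term drop out by \eqref{eq:mass}. Since $a_\gamma>a_\alpha>0$, Lemmas~\ref{lem:id} and~\ref{lem:symbol} give
\[
0\le\int\frac{a_\alpha A-a_\gamma B}{r^2}|\nabla_S\hat\mu|^2d\xi\le\lambda\int(A-B)|\nabla_S\hat\mu|^2d\xi-c\int B\,|\nabla_S\hat\mu|^2d\xi .
\]
In view of \eqref{eq:first}, $\nabla_S\hat\mu$ vanishes identically. Thus $\hat\mu$ is radial, and so is $\mu$.
\end{proof}

\begin{rem}
The choice $\Phi=0$ on $[0,1/m]$ and $\Phi=\infty$ elsewhere is equivalent to the flocking model of Burchard, Choksi and Topaloglu \cite{BCT} with mass $m$. Its minimizers were known to be radial for $2\le\gamma\le4$ \cite{Lopes} and, for suitable exponents, for large $m$ \cite{FL2}; see the survey \cite{Frank2}. Theorem~\ref{thm:sym} places no restriction on the mass.
\end{rem}

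\section{Uniqueness of minimizers}\label{sec:uniq}
In this section $d\ge1$, and we assume $\gamma>-2$ in addition to \eqref{eq:range}. The constants in \eqref{eq:four2} then satisfy $b_\gamma>\max\{b_\alpha,0\}$. Since minimizers may be singular measures, we work with a regularized problem and prove estimates which are uniform in the regularization.

\subsection{Regularized setting: a spectral gap}
Let $F(\rho)=\frac12\rho^2+\frac23\rho^{3/2}$. Let $g$ be the inverse of $F'(\rho)=\rho+\sqrt\rho$, extended by zero to $(-\infty,0]$. Then $g\in C^1(\R)$ and $0\le g'\le1$. Let $G(z)=e^{-|z|^2}$ and $P(f,h)=\iint G(x-y)\,df\,dh$, so that $P(\cdot)^{1/2}$ is a norm on finite signed measures. Given $\eps\in(0,1]$, $\eta\in[0,1]$, $\theta\ge0$ and a probability measure $\nu$, we consider
\begin{equation}\label{eq:F}
\cF[\rho]=E[\rho]+\eps\int F(\rho)\,dx+\frac\eta2P(\rho-\nu)+\theta M(\rho).
\end{equation}
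The $\eta$-term will select a given local minimizer, and the $\theta$-term will lead to a convex problem.

Fix $R>1$ and let $\Omega=\{|x|<R\}$. A \emph{state} is a pair $(u,\ell)$, with $u\in C(\overline\Omega)$ and $\ell$ an affine function, such that $\rho=g(u)$ is a centered probability density vanishing for $|x|\ge R-1$, and
\begin{equation}\label{eq:state}
\eps u+W*\rho+\eta\,G*(\rho-\nu)+\theta|x|^2=\ell\qquad\text{on }\overline\Omega .
\end{equation}
A state is determined by $\rho$, since $u=F'(\rho)$ on the open set $\{\rho>0\}$. Let $Y\subset L^2(\Omega)$ be the Hilbert space of real functions $f$ which vanish outside $\{u>0\}$ and satisfy $\int f^2/g'(u)<\infty$. Let $Y_0$ be the subspace of functions of mass zero, and let $Y_1\subset Y_0$ be the subspace of centered ones. The Hessian of $\cF$ is
\[
\cH(f,h)=\eps\int_{\{u>0\}}\frac{fh}{g'(u)}\,dx+Q(f,h)+\eta P(f,h).
\]
We call the state \emph{stable} if $\cH(f)\ge0$ for all $f\in Y_1$.

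\begin{lem}\label{lem:state}
For every state we have $\rho\in Y$, $\partial_j\rho\in Y_0$, and
\begin{align}
\cH(\partial_j\rho,h)&=\int\big(\eta\,\partial_jG*\nu-2\theta x_j\big)h\,dx&&\text{for }h\in Y_0,\label{eq:Htr}\\
\cH(\rho,f)&=\int\Big(\eta\,G*\nu-\frac\eps2\sqrt\rho-\theta|x|^2\Big)f\,dx&&\text{for }f\in Y_1.\label{eq:Hrho}
\end{align}
Moreover $|\nabla\ell|\le\eta$ and $w(1)-\eta\le\ell(0)\le2\cF[\rho]+\eta$.
\end{lem}
\begin{proof}
We can write $\rho=g(\zeta u)$ with a cut-off $\zeta\in C_c^\infty(\Omega)$. After a smooth truncation at large distances, $W$ has Fourier transform $O((1+r)^{-d-\alpha})$. So if $\rho\in H^s$, then \eqref{eq:state} gives $\zeta u\in H^{s+d+\alpha}$. Composition with $g$ preserves $H^s$ for $0\le s\le1$, and after finitely many steps we reach $\rho\in H^1$ and $u\in H^1(\Omega)$. Thus $\partial_j\rho=g'(u)\partial_ju\in Y_0$, and
\[
\eps\,\partial_ju+(W+\eta G)*\partial_j\rho=\partial_j\ell+\eta\,\partial_jG*\nu-2\theta x_j .
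\]
Testing with $h$ gives \eqref{eq:Htr}. Testing with $\rho$ makes the left side vanish, and we get $\nabla\ell=-\eta\int\rho\,\nabla G*\nu$, where $|\nabla G|\le1$.

On $\{u>0\}$ we have $\rho/g'(u)=\rho F''(\rho)=u-\frac12\sqrt\rho$. Hence $\rho\in Y$, and \eqref{eq:state} implies \eqref{eq:Hrho}. Finally, testing \eqref{eq:state} with $\rho$ gives
\[
\ell(0)=\eps\int\rho F'(\rho)+2E[\rho]+\eta P(\rho,\rho-\nu)+\theta M(\rho).
\]
The bounds on $\ell(0)$ follow from $0\le\rho F'\le2F$, $W\ge w(1)$ and $0\le G\le1$.
\end{proof}

Until the end of this subsection, $C$ denotes constants depending only on $d,\alpha,\gamma,R$. For $f$ supported in $\overline\Omega$, let $\|f\|$ be its norm in $H^{-(d+\gamma)/2}(\R^d)$. Multiplication by a fixed polynomial is bounded in this norm, $P(f)\le C\|f\|^2$, and $\int\phi f$ is bounded by a constant times $\|f\|$, uniformly for $\phi$ in a bounded subset of $C^\infty(\R^d)$. If $f$ has mass zero, the choice $\phi=(e^{-i\xi\cdot x}-1)/r$ gives $|\hat f(\xi)|\le Cr\|f\|$ for $r\le1$. As $\gamma<2$, we deduce that
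\begin{equation}\label{eq:equiv}
C^{-1}\|f\|\le[f]_\gamma\le C\|f\|\qquad\text{if }\textstyle\int f=0 .
\end{equation}
We now show that stability improves itself to uniform stability.

\begin{lem}\label{lem:gap}
There are $\eps_0,\kappa>0$, depending only on $d,\alpha,\gamma,R$, such that for $\eps,\eta\le\eps_0$ every stable state satisfies
\[
\cH(f)\ge\frac{\kappa}{\sqrt{1+\theta}}\,[f]_\gamma^2\qquad\text{for all }f\in Y_1 .
\]
\end{lem}
\begin{proof}
We begin with two consequences of \eqref{eq:Htr}. If $h\in Y_0$ and $v=\int xh$, then $h+v\cdot\nabla\rho\in Y_1$, and so
\[
0\le\cH(h+v\cdot\nabla\rho)=\cH(h)-2\theta|v|^2+2\eta\int(v\cdot\nabla G*\nu)\,h-\eta\int\big((v\cdot\nabla)^2G*\nu\big)\rho .
\]
Therefore
\begin{equation}\label{eq:Y0}
\cH(h)\ge-C\eta\|h\|^2\qquad\text{for all }h\in Y_0 .
\end{equation}
Also, $Q(\partial_j\rho)\le\cH(\partial_j\rho)\le2\theta+C$. For $r$ large we have $B\le A-B$, while the remaining frequencies are controlled by $|\hat\rho|\le1$. Hence \eqref{eq:four} gives $[\partial_j\rho]_\gamma^2\le Q(\partial_j\rho)+C$, and
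\begin{equation}\label{eq:rhobound}
\|\rho\|+\|\partial_j\rho\|\le C\sqrt{1+\theta}.
\end{equation}

Let $\kappa_*\ge0$ be the infimum of $\cH(f)$ over $f\in Y_1$ with $[f]_\gamma=1$. We may assume $\kappa_*\le1$. By \eqref{eq:four}, such functions satisfy $\eps\int f^2/g'(u)\le\cH(f)+1$. Locally integrable convolution kernels define compact operators on $L^2(\Omega)$, so the infimum is attained at some $f$. For this function
\begin{equation}\label{eq:eig}
\eps\|f\|_{L^2}^2\le2,\qquad Q(f)\le\kappa_*,\qquad|\cH(f,h)|\le\kappa_*[h]_\gamma\quad\text{for all }h\in Y_1,
\end{equation}
the last inequality coming from the Euler--Lagrange equation for $f$.

Since $f$ is centered, the functions $x_kf$ lie in $Y_0$. From $2x\cdot y=|x|^2+|y|^2-|x-y|^2$ we obtain
\begin{equation}\label{eq:comm}
\sum_k\cH(x_kf)=\cH(f,|x|^2f)-\frac12\iint|x-y|^2(W+\eta G)(x-y)f(x)f(y)\,dx\,dy .
\end{equation}
By \eqref{eq:Y0} the left side is at least $-C\eta$. By \eqref{eq:four2} and Lemma~\ref{lem:symbol}, the last term, including its sign, is at most
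\[
\tfrac12\big(\lambda Q(f)-c\,[f]_\gamma^2\big)+C\eta\le\tfrac12(\lambda\kappa_*-c)+C\eta .
\]
For the remaining term, put $q=\int|x|^2f$ and $v=\int x|x|^2f$, so that $|q|+|v|\le C$. The function $h=|x|^2f-q\rho+v\cdot\nabla\rho$ belongs to $Y_1$, and $[h]_\gamma\le C\sqrt{1+\theta}$ by \eqref{eq:equiv} and \eqref{eq:rhobound}. Now \eqref{eq:Htr}, \eqref{eq:Hrho} and \eqref{eq:eig} give
\begin{align*}
\cH(f,|x|^2f)&=\cH(f,h)+q\,\cH(\rho,f)-\cH(v\cdot\nabla\rho,f)\\
&\le C\sqrt{1+\theta}\,\kappa_*+C\eta+C\sqrt\eps-\theta q^2 .
\end{align*}
Inserting the three estimates in \eqref{eq:comm}, we arrive at $c\le C\sqrt{1+\theta}\,\kappa_*+C(\eta+\sqrt\eps)$. The lemma follows if $\eps_0$ is small.
\end{proof}

\subsection{Regularized setting: continuation}
Fix $M_0>1$ and a real number $e_0$ with $2e_0<w(\infty)$. By \eqref{eq:far} there is $\delta>0$ such that, for all large $R$, we have $(R-1)^2\ge2M_0$ and
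\[
W*\mu(x)\ge2e_0+\delta\qquad\text{whenever }|x|\ge R-1\text{ and }M(\mu)\le M_0 .
\]
We fix such an $R$ and decrease $\eps_0$ so that $\eps_0(R+2)<\delta$. From now on $\eps,\eta\le\eps_0$. We call a state \emph{admissible} if it is stable and
\[
M(\rho)\le M_0,\qquad\cF[\rho]\le e_0+\theta M_0 .
\]
For such a state, \eqref{eq:state} and the bounds on $\ell$ in Lemma~\ref{lem:state} give
\begin{equation}\label{eq:conf}
\eps u(x)\le\eta(R+2)-\delta+\theta\big(2M_0-|x|^2\big)<0\qquad\text{for }R-1\le|x|\le R .
\end{equation}

\begin{lem}\label{lem:cont}
For each $\eps\le\eps_0$ there is at most one admissible state with $\eta=\theta=0$. Moreover, there are $\eta_0,C>0$, independent of $\eps$ and $\nu$, with the following property. If $\rho$ is the density of an admissible state with $\theta=0$, $\eta\le\eta_0$ and $M(\rho)\le M_0-1$, then the admissible state with $\eta=\theta=0$ exists, and its density $\rho_\eps^*$ satisfies $P(\rho-\rho^*_\eps)^{1/2}\le C\eta$.
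\end{lem}
\begin{proof}
We keep $\eps$ and $\nu$ fixed and let $(\eta,\theta)$ vary.

\vskip 4pt
\underline{Stability is open and closed.} Let $\Pi$ be the orthogonal projection of $L^2(\Omega)$ onto the orthogonal complement of the $(d+1)$-dimensional space $\{\sqrt{g'(u)}\,l: l\text{ affine}\}$, and set
\[
\mathcal S\phi=\eps\phi+\Pi\Big(\sqrt{g'(u)}\;(W+\eta G)*\big(\sqrt{g'(u)}\,\Pi\phi\big)\Big).
\]
This self-adjoint operator is $\eps$ plus a compact operator, and it depends continuously in norm on $(u,\eta)$. It represents $\cH$ on $\{f/\sqrt{g'(u)}:f\in Y_1\}$, and it equals $\eps$ on the orthogonal complement of this space. So a state is stable if and only if $\mathcal S\ge0$. In that case $\mathcal S$ is injective by Lemma~\ref{lem:gap}, and hence bounded below by a positive constant. Thus stability is both an open and a closed condition on states.

\vskip 4pt
\underline{Local branches.} Equation \eqref{eq:state} and the constraints $\int g(u)=1$, $\int xg(u)=0$ form a $C^1$ system for $(u,\ell)$, with values in $C(\overline\Omega)\times\R^{d+1}$. Its linearization is a compact perturbation of an isomorphism. Let $(\tilde u,\tilde\ell)$ be in its kernel at an admissible state. Then $f=g'(u)\tilde u\in Y_1$ and $\eps\tilde u+(W+\eta G)*f=\tilde\ell$. Testing with $f$ gives $\cH(f)=0$, so $f=0$ by Lemma~\ref{lem:gap}. It follows that $\tilde\ell=\eps\tilde u$ vanishes on $\{u>0\}$, and hence everywhere.

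By the implicit function theorem, the solutions near an admissible state form a $C^1$ graph over $(\eta,\theta)$. They are states, thanks to the strict inequality in \eqref{eq:conf}, and they are stable. Along a curve in this graph we have $\dot\rho\in Y_1$ and
\begin{equation}\label{eq:dot}
\cH(\dot\rho)=-\dot\eta\,P(\rho-\nu,\dot\rho)-\dot\theta\,\dot M,\qquad\dot\cF=\frac{\dot\eta}2P(\rho-\nu)+\dot\theta\,M .
\end{equation}

\vskip 4pt
\underline{Compactness.} For admissible states with $\theta$ in a bounded interval, $\ell$ is bounded by Lemma~\ref{lem:state}. As $W\ge w(1)$, equation \eqref{eq:state} bounds $u$ from above. So $\rho$ is uniformly bounded, and by \eqref{eq:state} again the functions $u$ are uniformly bounded and equicontinuous. Every limit is an admissible state. Consequently, a branch can be continued along a path of parameters as long as the two inequalities defining admissibility are preserved.

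\vskip 4pt
\underline{Increasing $\theta$.} Take $\eta=0$ and $\dot\theta=1$. Then \eqref{eq:dot} gives $\dot M\le0$ and $\dot\cF\le M_0$. Hence every admissible state with $\eta=\theta=0$ continues to a branch of admissible states defined for all $\theta\ge0$. On this branch $\ell$ is constant in $x$, and
\[
\int_\Omega(\ell-\theta|x|^2)_+\,dx\le\eps\int_\Omega(\rho+\sqrt\rho)\,dx+\int_\Omega|W*\rho|\,dx\le C .
\]
Thus $\ell_+/\theta\to0$ as $\theta\to\infty$. Since $\theta|x|^2\le\ell-w(1)$ on the support of $\rho$, this support shrinks to the origin.

Consider two such branches, and let $f=\rho_1-\rho_2$. As $0\le g'\le1$, we have
\[
\eps\|f\|_{L^2}^2\le\eps\int(u_1-u_2)f\,dx=-Q(f)\le\|f\|^2_{L^2}\int_{|z|\le2s}|W(z)|\,dz
\]
if both supports lie in $\{|x|\le s\}$. So the branches coincide for large $\theta$. The set of $\theta$ where they coincide is closed, and it is open by the implicit function theorem. Hence they coincide at $\theta=0$, which proves the first claim.

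\vskip 4pt
\underline{Decreasing $\eta$.} Take $\theta=0$ and $\dot\eta=-1$. Then $\dot\cF\le0$, and Lemma~\ref{lem:gap} gives
\[
\kappa[\dot\rho]_\gamma^2\le P(\rho-\nu,\dot\rho)\le C[\dot\rho]_\gamma .
\]
Therefore $P(\dot\rho)^{1/2}+|\dot M|\le C$, with $C$ independent of $\eps$ and $\nu$. If $\eta_0\le\min\{\eps_0,1/C\}$, the branch starting from $\rho$ remains admissible down to $\eta=0$. Integrating $\dot\rho$ along it proves the second claim.
\end{proof}

\subsection{General measures}
It remains to approximate an arbitrary local minimizer by admissible states.

\begin{thm}\label{thm:uniq}
Let $d\ge1$, $-d<\alpha<\gamma<2$ and $\gamma>-2$. Then $E$ has exactly one local minimizer up to translation. It is the global minimizer, and it is invariant under every isometry that fixes its center of mass.
\end{thm}
\begin{proof}
A compactly supported global minimizer exists by \cite{CCP}, and $E$ is invariant under isometries. So it suffices to show that any two centered local minimizers $\mu_1,\mu_2$ are equal. By Lemma~\ref{lem:EL} we can choose the constants above so that, for $i=1,2$, we have $E[\mu_i]<e_0$ and $M(\mu_i)<M_0-1$, and $\mu_i$ is supported in $\Omega$. Fix $\eta\in(0,\eta_0]$, and let $\mu$ be one of the two measures.

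Let $\mu$ minimize $E$ in the closed $d_2$-ball $\mathcal B$ about it. Take $\theta=0$ and $\nu=\mu$, and minimize $\cF$ over the probability densities in $\mathcal B\cap L^2(\Omega')$, where $\Omega'=\{|x|<R+1\}$. No condition is imposed on the center of mass. The mollifications of $\mu$ are competitors. Their energies tend to $E[\mu]$ by dominated convergence, because mollifications of $|W|$ are bounded by $C(1+|W|)$ on bounded sets. Hence a minimizer $\rho_\eps$ exists, by weak compactness in $L^2$, and
\[
E[\mu]+\frac\eta2P(\rho_\eps-\mu)\le\cF[\rho_\eps]\le E[\mu]+o(1)\qquad\text{as }\eps\to0 .
\]
It follows that $\rho_\eps\to\mu$ weakly, and thus in $d_2$. In particular $\rho_\eps$ lies in the interior of $\mathcal B$ for small $\eps$.

Put $U=W*\rho_\eps+\eta\,G*(\rho_\eps-\mu)$. The first variation gives a constant $\ell$ such that $\eps F'(\rho_\eps)+U\ge\ell$ a.e.\ in $\Omega'$, with equality where $\rho_\eps>0$. This means that $\rho_\eps=g(u)$ with $u=(\ell-U)/\eps$. As $U$ is bounded below, $\rho_\eps$ is bounded, and so $u$ is continuous. Testing with $\rho_\eps$ gives $\ell\le2\cF[\rho_\eps]+\eta$, as before. The second variation gives $\cH(f)\ge0$ for bounded $f$ of mass zero supported in one of the sets $\{\rho_\eps\ge1/n\}$, and by density for all $f\in Y_0$.

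Now translate $\rho_\eps$, $u$, $\nu$ and $\Omega'$ so that $\rho_\eps$ becomes centered. The translation vector tends to zero with $\eps$. For small $\eps$ the translated ball contains $\overline\Omega$, and we have $M(\rho_\eps)\le M_0-1$ and $\cF[\rho_\eps]\le e_0$. As in \eqref{eq:conf}, $\eps u\le2\eta-\delta<0$ at all points of the translated ball with $|x|\ge R-1$. The restriction of $(u,\ell)$ to $\overline\Omega$ is therefore an admissible state, and Lemma~\ref{lem:cont} gives $P(\rho_\eps-\rho_\eps^*)^{1/2}\le C\eta$.

The density $\rho^*_\eps$ is the same for $\mu_1$ and $\mu_2$, because $\nu$ plays no role when $\eta=0$. Letting $\eps\to0$ we obtain $P(\mu_1-\mu_2)^{1/2}\le2C\eta$. Since $\eta$ can be arbitrarily small, $\mu_1=\mu_2$.
\end{proof}

\section{Further remarks on global minimizers}\label{sec:rem}

\subsection{Uniqueness for strongly singular potentials}
The proof of Lemma~\ref{lem:gap} needs $\gamma>-2$. For smaller $\gamma$ we use Theorem~\ref{thm:sym} instead. For $\alpha\le2-d$ we combine it with an argument of Perron--Frobenius type (compare \cite{FHK,FH}), carried out with Moreau's decomposition along dual cones \cite{Moreau}. A projection then reaches $\alpha\le4-d$.

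\begin{thm}\label{thm:sing}
Let $-d<\alpha<\gamma\le-2$ and $\alpha\le4-d$. Then the global minimizer of $E$ is unique up to translation.
\end{thm}
\begin{proof}
Here $d\ge3$, and centered global minimizers are radial by Theorem~\ref{thm:sym}.

\vskip 4pt
\underline{The case $\alpha\le2-d$.} We claim that a centered global minimizer $\mu$ has a radially nonincreasing density. Let $s=(d+\alpha)/2\in(0,1]$. Then $[\cdot]_\alpha$ is a Hilbert norm on $\dot H^{-s}$, and $f\mapsto|\alpha|^{-1}|\cdot|^\alpha*f$ is the corresponding duality map onto $\dot H^s$. We use quasi-continuous representatives of functions in $\dot H^s$, so that their pairing with a measure of finite energy is given by integration \cite{Landkof}. Below, ``odd'' means odd in $x_1$, and $\R^d_+=\{x_1>0\}$.

Let $\mathcal X$ be the closure in $\dot H^{-s}$ of $\{\psi\mu:\psi\text{ bounded and odd}\}$. Let $\mathcal C\subset\mathcal X$ be the closure of the cone where $\psi\ge0$ on $\R^d_+$. By \eqref{eq:four} and \eqref{eq:equiv}, $Q$ extends continuously to $\mathcal X$, and by Lemma~\ref{lem:EL} it is nonnegative there. Set $f=-\partial_1\mu$. The proof of \eqref{eq:first}, with translations in place of rotations, shows that $f\in\dot H^{-s}$ and $Q(f)\le0$.

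In fact $f\in\mathcal X$. To see this, let $v\in\dot H^s$ be odd and annihilate $\mathcal X$. Then $v=0$ $\mu$-a.e. Since $s\le1$, the parts $v_\pm$ belong to $\dot H^s$. The functions $t\mapsto\int v_\pm(x+te_1)\,d\mu(x)$ are differentiable and nonnegative, and they vanish at $t=0$. So their derivatives $\langle f,v_\pm\rangle$ at $t=0$ vanish, and $\langle f,v\rangle=0$ as required.

Let $f_1$ be the projection of $f$ on $\mathcal C$, and put $f_2=f_1-f$ and $v=|\alpha|^{-1}|\cdot|^\alpha*f_2$. Then $\langle f_1,v\rangle=0$, and $\langle h,v\rangle\ge0$ for $h\in\mathcal C$. So the odd function $v$ is nonnegative $\mu$-a.e.\ on $\R^d_+$. Let $v_*$ be the odd function which equals $v_-$ on $\R^d_+$. Then $v_*\in\dot H^s$ and
\[
(v,v_*)_{\dot H^s}\le-(v_*,v_*)_{\dot H^s}.
\]
This is clear for $s=1$. For $s<1$ it holds because the squared norm of an odd function $\phi$ is a multiple of
\[
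\iint_{\R^d_+\times\R^d_+}\Big((\phi(x)-\phi(y))^2(k-\bar k)+4\phi(x)^2\,\bar k\Big)dx\,dy ,
\]
where $k=|x-y|^{-d-2s}\ge\bar k=|x-\bar y|^{-d-2s}$ and $\bar y$ is the mirror image of $y$. On the other hand $v_*=0$ $\mu$-a.e.\ and $f_2\in\mathcal X$, so $(v,v_*)_{\dot H^s}$, which is a multiple of $\langle f_2,v_*\rangle$, vanishes. Hence $v\ge0$ on all of $\R^d_+$.

By the composition formula for Riesz kernels, $\tilde v=|\gamma|^{-1}|\cdot|^\gamma*f_2$ is a positive multiple of $|\cdot|^{\gamma-\alpha-d}*v$. Suppose that $f_2\ne0$. For $x,y$ in a bounded part of $\R^d_+$ we have
\[
|x-y|^{\gamma-\alpha-d}-|x-\bar y|^{\gamma-\alpha-d}\ge c\,x_1y_1,
\]
and the left side is positive for all $x,y\in\R^d_+$. So $\tilde v\ge c'x_1$ on the part of $\R^d_+$ near the support of $\mu$, with $c'>0$. Since $\tilde v\in H^s_{\rm loc}$ and $f_1\in\mathcal C$, we obtain
\[
0\le Q(f_1+f_2)=Q(f)+4Q(f_1,f_2)\le-4\langle f_1,\tilde v\rangle\le-4c'\langle f_1,x_1\rangle .
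\]
Every smooth odd $\phi$ is locally bounded by a multiple of $|x_1|$, so $|\langle f_1,\phi\rangle|\le C_\phi\langle f_1,x_1\rangle\le0$. Thus $f_1=0$. But then $v=|\alpha|^{-1}\partial_1(|\cdot|^\alpha*\mu)$, which is negative for large $x_1$, a contradiction. Hence $f_2=0$, so $\partial_1\mu\le0$ on $\R^d_+$. As $\mu$ is radial and has no atom, the claim follows.

In particular, every centered global minimizer is equivalent to Lebesgue measure on a ball about the origin. Given two of them, we may assume $\mu_2\ll\mu_1$. Lemma~\ref{lem:EL} gives $Q(\mu_1,\mu_2)=2E[\mu_1]$, so $\frac12(\mu_1+\mu_2)$ is a global minimizer too. By the same lemma all global minimizers have the same value of $I_\alpha$. Since $I_\alpha$ is strictly convex, $\mu_1=\mu_2$.

\vskip 4pt
\underline{The case $2-d<\alpha\le4-d$.} Let $\pi:\R^d\to\R^{d-2}$ be a coordinate projection. For $p>2-d$, the average of $|\pi Oz|^p$ over $O\in O(d)$ equals $\beta_p|z|^p$ with $0<\beta_p<\infty$. Let $\tilde E$ be the energy on $\R^{d-2}$ with potential $|z|^\gamma/(\gamma\beta_\gamma)-|z|^\alpha/(\alpha\beta_\alpha)$. Then
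\[
E[\mu]=\int_{O(d)}\tilde E\big[(\pi O)_\#\mu\big]\,dO\ge\min\tilde E .
\]
After a rescaling, the first case applies to $\tilde E$. It has a unique centered minimizer $\tilde\mu$, which is a mixture of uniform measures on balls about the origin. The uniform measure on a ball in $\R^{d-2}$ is the image under $\pi$ of the uniform measure on a sphere in $\R^d$. So $\tilde\mu$ is the projection of a radial measure, and $\min E=\min\tilde E$. Any centered global minimizer $\mu$ of $E$ is radial, and therefore satisfies $\pi_\#\mu=\tilde\mu$. This determines $\hat\mu$ on $\R^{d-2}$, and by symmetry everywhere.
\end{proof}

\subsection{The phase diagram and discrete minimizers}
For $2\le\gamma\le4$ and $-d<\alpha<2$, strict convexity shows that the global minimizer is unique up to translation, and hence radial \cite{Lopes,CS,Frank1,FM}. Adding Theorems~\ref{thm:sym}, \ref{thm:uniq} and~\ref{thm:sing}, we reach the following statement.

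\begin{thm}\label{thm:all}
Let $d\ge1$, $-d<\alpha<\gamma\le4$ and $\alpha<2$. Then every global minimizer of $E$ is radially symmetric about its center of mass. It is unique up to translation, except possibly when $d\ge7$ and $4-d<\alpha<\gamma\le-2$.
\end{thm}

\begin{rem}[Optimality of the range]
Let $d\ge2$. For $\alpha>2$ the global minimizers have finite support \cite{CFP} and negative energy, so they are not radial. For $\alpha=2$ and $\gamma>4$ they are the uniform measures on the vertices of a regular simplex \cite{DLM2}. If $\gamma>4$ is fixed and $\alpha\uparrow2$, centered minimizers have bounded moments of order $\gamma$ and accumulate at such measures. So they are not radial for $\alpha$ close to $2$ either. Thus neither of the numbers $2$ and $4$ in Theorem~\ref{thm:all} can be increased.
\end{rem}

\begin{rem}[Convergence of discrete minimizers]
Let $\mu^n$ be the centered empirical measure of any minimizer of $\sum_{i\ne j}W(x_i-x_j)$ over $n$ points. The measures $\mu^n$ have uniformly bounded supports, and their limit points are global minimizers of $E$. This was proved in \cite{CCH} for $\alpha\ge1$, and in \cite{CP} for $\alpha>0$ and also for $d\ge3$, $\alpha>2-d$, $\alpha\gamma\ne0$. For these exponents, wherever Theorem~\ref{thm:all} gives uniqueness, the whole sequence $\mu^n$ therefore converges. Its limit is radial and does not depend on which discrete minimizers are chosen.
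\end{rem}

\end{document}
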